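\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem*{question*}{Question}
\newcommand{\E}{\mathbb E}
\newcommand{\prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\bn}{\mathbf n}
\newcommand{\one}{\mathbf 1}
\newcommand{\Cp}{\operatorname{Cap}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{On the Time to Equilibrium of Spin Glass Dynamics from a Random Start}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Langevin dynamics on the sphere and Glauber dynamics on the hypercube for mixed spin glasses of lowest degree $p\geq3$. The dynamics start independently of the disorder and run at a fixed temperature or along a cooling schedule. We show that until time $\exp(N^\alpha)$, for any $\alpha<1-2/p$, the energy stays macroscopically below its optimum, and the law of the process is asymptotically singular to every Gibbs measure of the spin glass phase. The proof combines restricted free energy estimates for caps with a stability inequality for reversible dynamics that is uniform in time.
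\end{abstract}

\maketitle

\section{Introduction}

A glass is made by cooling a system that knows nothing about its low temperature states. Markov chain algorithms are used in the same way: one draws a configuration at random, lowers the temperature, and waits. For the $p$-spin glasses, it has long been expected that this procedure neither equilibrates nor finds a near ground state in any reasonable time. In this paper we prove this on stretched exponential time scales, for the following models.

The state space $\Omega$ is the unit sphere of $\R^N$ or the cube $\{\pm N^{-1/2}\}^N$, with uniform probability measure $dx$. Fix $3\leq p\leq P$ and $\xi(t)=\sum_{k=p}^Pc_k^2t^k$ with $c_p\neq0$ and $\xi(1)=1$. The \emph{Hamiltonian} is
\[
H(x)=\sqrt N\sum_{k=p}^Pc_k\ip{G_k}{x^{\otimes k}},\qquad x\in\R^N,
\]
where the tensors $G_k$ have independent standard Gaussian entries. Thus $\E H(x)H(y)=N\xi(\ip xy)$. The \emph{Gibbs measure} is $d\pi_\beta=Z_\beta^{-1}e^{\beta H}dx$. We write $E_0=\lim N^{-1}\E\max_\Omega H$ for the ground state energy, and $\beta_c$ for the largest $\beta$ with $\lim N^{-1}\E\log Z_\beta=\beta^2/2$.

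For a potential $U$, set
\[
\cL_U\phi=\frac1{2N}\big(\Delta\phi+\nabla U\cdot\nabla\phi\big)
\qquad\text{or}\qquad
\cL_U\phi(x)=\frac1N\sum_{y\sim x}\frac{e^{U(y)}}{e^{U(x)}+e^{U(y)}}\big(\phi(y)-\phi(x)\big).
\]
The first operator generates \emph{Langevin dynamics} on the sphere. The second defines \emph{Glauber dynamics} on the cube, which we run in discrete time with kernel $I+\cL_U$. Both are reversible for $e^Udx$. Given a schedule $(\beta_t)$, let $(X_t)$ be the process that uses the potential $\beta_tH$ at time $t$. A constant schedule is a \emph{quench}, and an increasing one is \emph{simulated annealing}.

Most rigorous evidence for slow relaxation concerns initial states that depend on $H$. Gheissari and Jagannath \cite{GJ} showed that the spectral gap of the pure spherical model is exponentially small at low temperature, by comparing restricted free energies of caps and bands around the deepest critical points. Related bottlenecks have since been found in many other regimes; see, e.g., \cite{BJ,EMS,KW}. For the Sherrington--Kirkpatrick model, slow mixing is known from worst case states at low temperature \cite{Sel25} and from Gibbs-typical states for all $\beta>1$ \cite{OAI}. Such results show that a deep well is hard to leave. They do not exclude that a randomly started process falls directly into the right wells with the right probabilities.

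Much less is known from a random start. On bounded time scales, the spherical dynamics obeys the Cugliandolo--Kurchan equations \cite{CK,BDG}. On those scales it is also a stable function of the disorder, so overlap gap methods keep it away from the ground state \cite{GJW,HS21}. In this way Sellke \cite{Sel23} identified its low temperature limiting energy in the pure case, and Huang and Sellke \cite{HS25} showed that it does not find stable wells. The stability estimates involved deteriorate exponentially in time. Long time results are available for random hopping dynamics \cite{BBC}, whose jump chain ignores $H$. The difficulty of proving lower bounds from a natural initialization is discussed in \cite[Section 7.5.3]{Wein}; it was overcome for planted cliques in \cite{CMZ}. We are not aware of a published superpolynomial lower bound for Langevin or Glauber dynamics of a $p$-spin glass from a random start. We give one here for every $p\geq3$ and every mixture.

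\subsection{Statement of Main Results}

Throughout the paper, fix
\[
0<\alpha<1-\frac2p,\qquad T=\exp(N^\alpha).
\]
The initial state $X_0$ is independent of $H$. The schedule is any deterministic nondecreasing step function with values in $[0,\log N]$ and at most $N^{1-\alpha}/\log N$ jumps. It may depend on $N$, and all estimates are uniform over such schedules.

\begin{thm}\label{thm:main}
On both the sphere and the cube, the following hold for all large $N$.
\begin{enumerate}
\item There are $\delta(\xi)>0$ and $c>0$ such that
\[
\prob\Big(\max_{t\leq T}H(X_t)\geq(E_0-\delta)N\Big)\leq e^{-cN}.
\]
\item For every $\beta>\beta_c$ there is $c>0$ such that, with probability at least $1-e^{-cN}$,
\[
\inf_{t\leq T}\big\|\prob(X_t\in\cdot\mid H)-\pi_\beta\big\|_{\mathrm{TV}}\geq1-e^{-cN}.
\]
\end{enumerate}
\end{thm}

Both parts come from one estimate. For $A\subset\Omega$ and $\beta\in(0,\infty]$, define the \emph{restricted free energy}
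\[
F(A;U)=\frac1{\beta N}\log\int_Ae^{\beta U}dx\quad(\beta<\infty),\qquad F(A;U)=\frac1N\sup_AU\quad(\beta=\infty),
\]
and let $f=\lim\E F(\Omega;H)$. The parameter $\beta$ need not be related to the schedule.

\begin{prop}\label{prop:main}
For every $\beta\in(0,\infty]$ and $\rho\in(0,1]$ there are $\delta(\xi,\beta,\rho)>0$ and $c>0$ such that, for large $N$, with probability at least $1-e^{-cN}$,
\[
F\Big(\big\{z\in\Omega:\max_{t\leq T}|\ip{X_t}z|\geq\rho\big\};H\Big)\leq f-\delta.
\]
\end{prop}

In particular, the whole trajectory is nearly orthogonal to every near ground state.

As in \cite{GJ}, the obstruction is found in the free energies of caps. Here we ask how they react when a small part of the disorder is resampled. We show that a cap of nearly full free energy then loses free energy, at a rate that does not depend on its size. Its value is due to a fluctuation of $H$ located in the direction of its dominant states. On the other hand, a process that has only just reached a small overlap with such a state cannot yet have felt this fluctuation. Hence the caps selected by the dynamics lose free energy at a much smaller rate, and so cannot have been dominant.

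The second step requires a perturbation bound that survives for very long times. It plays the role that the stability of the Poincar\'e inequality plays in \cite{GJ}. We show that changing the potential by $L$ in supremum norm changes the relevant probabilities by a factor of at most $\exp(CLN\log N)$, however long the dynamics runs. The reason is that its total entropy production is bounded. Entropy production was used to bound response functions by Cugliandolo, Dean and Kurchan \cite{CDK}, and the quantity that we estimate resembles the one in the localization of electrical flows \cite{SRS}. Resampling the disorder is familiar from the study of chaos \cite{Cha} and from ensemble overlap gap arguments \cite{GJW,HS25}.

\begin{rem}
We do not obtain exponential time scales or a sharp value of $\delta$. The assumption $p\geq3$ is used in both the static and the dynamical estimates.
\end{rem}

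\subsection*{Further Questions}
Two natural strengthenings of Theorem~\ref{thm:main} are not reached by our argument.

\begin{question*}
For general mixtures and schedules, can $E_0-\delta$ be replaced by any energy above the algorithmic threshold of \cite{HS21}?
\end{question*}

\begin{question*}
Does part (2) hold, for some $\alpha>0$, in the Sherrington--Kirkpatrick model?
\end{question*}

\section{Preliminaries}

In this section we fix notation and extract two consequences of the Parisi formula: the free energy has a linear upper tail, and it responds at most quadratically to an external field.

\subsubsection*{Notation}
An event holds \emph{with overwhelming probability} if it fails with probability at most $e^{-cN}$ for large $N$, where $c>0$ may depend on all fixed parameters. Constants $C$ depend only on $\xi$ and $\beta$. For a unit vector $y$, let $\Cp(y,r)=\{z\in\Omega:\ip zy\geq r\}$.

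For closed $B\subset\Omega$, let $\pi(\cdot\,|B;U)$ be the probability measure on $B$ proportional to $e^{\beta U}dx$. When $\beta=\infty$, it is the point mass at the lexicographically first maximizer of $U$ on $B$. We use the following elementary facts without further comment.
\begin{itemize}
\item The free energy of a union of $e^{o(N)}$ sets exceeds their largest free energy by $o(1)$.
\item If $F(A;U)\leq F(B;U)-\epsilon$, then $\pi(A|B;U)\leq e^{-\beta\epsilon N}$, which means $0$ when $\beta=\infty$.
\item If $U$ is a Gaussian process with variances at most $\sigma^2N$, then $F(A;U)$ deviates from its mean by $\epsilon$ with probability at most $2e^{-N\epsilon^2/2\sigma^2}$.
\item The map $U\mapsto F(B;U)$ is convex, and
\begin{equation}\label{eq:jensen}
F(B;U')\geq F(B;U)+\frac1N\int(U'-U)\,d\pi(\cdot\,|B;U).
\end{equation}
\end{itemize}

\subsection{Regularity of $H$}
A net argument bounds the injective norm of each $G_k$ by $C\sqrt N$. Hence there is $K=K(\xi)\geq2$ such that, with probability at least $1-e^{-N}$,
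\begin{equation}\label{eq:reg}
|H(x)|\leq KN|x|^3\quad\text{and}\quad|\nabla H(x)|\leq KN\qquad\text{for all }|x|\leq2.
\end{equation}
We call $H$ \emph{regular} if \eqref{eq:reg} holds.

\subsection{Previous Results}
Let $\beta<\infty$. The Parisi formula states that $\beta f=\min_\zeta\mathcal P(\zeta)$, for a continuous functional $\mathcal P$ of probability measures on $[0,1]$. See \cite{Pan13} for the cube and \cite{Tal06,Chen} for the sphere. Let $\zeta_\beta$ be the minimizer, and put $\gamma(t)=\beta\zeta_\beta([0,t])$ and $\hat\gamma(t)=\int_t^1\gamma$. On the cube, let $\Phi$ solve
\[
\partial_t\Phi+\tfrac12\xi''(t)\big(\Phi_{xx}+\gamma(t)\Phi_x^2\big)=0,\qquad\Phi(1,x)=\beta^{-1}\log\cosh\beta x.
\]
It is even in $x$, and $|\Phi_x|\leq1$. Let $dY_t=\xi''\gamma\Phi_x(t,Y_t)dt+\sqrt{\xi''}\,dB_t$ with $Y_0=0$. Then $\Phi_x(t,Y_t)$ is a martingale, and we let $\Gamma(t)$ be its second moment. Define
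\[
g(t)=\xi''(t)(\Gamma(t)-t)\quad\text{on the cube},\qquad g(t)=\xi'(t)-\int_0^t\hat\gamma^{-2}\quad\text{on the sphere}.
\]
We use the following facts.
\begin{itemize}
\item[(P1)] The function $\beta\mapsto\beta f$ is differentiable, with derivative $\beta(1-\int\xi\,d\zeta_\beta)=\int_0^1\xi'\gamma$. Moreover $\zeta_\beta\neq\delta_0$ for $\beta>\beta_c$ \cite{Pan13,Tal06}.
\item[(P2)] Each point in the support of $\zeta_\beta$ lies in $[0,1)$ and maximizes $q\mapsto\int_0^qg$ \cite{JT,Tal06}.
\item[(P3)] Uniformly over $|a|\leq1$, the quantity $\E F(\Omega;H+N\ip a\cdot)-f$ is at most $\hat\gamma(0)|a|^2/2+o(1)$ on the sphere, and at most $N^{-1}\sum_i(\Phi(0,\sqrt Na_i)-\Phi(0,0))+o(1)$ on the cube. These are the Crisanti--Sommers formula \cite{Tal06,Chen} and Guerra's bound \cite{Gue,Pan13} with a field, evaluated at $\zeta_\beta$.
\end{itemize}

Without a quadratic term, $\zeta_\beta$ has an atom at the origin; for the cube this is due to Auffinger and Chen \cite{AC}. We need a version that is uniform in $\beta$.

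\begin{lem}\label{lem:atom}
There are $\kappa_0>0$ and $\chi\geq1$, depending only on $\xi$, such that $\gamma(0)\geq\min(\beta,\kappa_0)$ and $\hat\gamma(0)\leq\chi$. On the cube, also $|\Phi_{xx}|\leq\chi$ on $[0,\frac12]\times\R$.
\end{lem}

\begin{proof}
Constants in this proof depend only on $\xi$. By (P1), $\int\xi'\gamma\leq E_0$. As $\gamma$ is nondecreasing, $\hat\gamma(0)$ and $\gamma(3/4)$ are bounded by a constant. On $[0,3/4]$, in the time variable $\xi'(t)$, the bounded function $\Phi_x$ solves a backward heat equation with the bounded drift $\gamma\Phi_x$. The interior gradient estimate then bounds $\Phi_{xx}$ on $[0,\frac12]\times\R$.

It follows that $\Gamma(t)\leq\chi^2\xi'(t)$ for $t\leq\frac12$ on the cube, and $g(t)\leq\xi'(t)-t/\chi^2$ on the sphere. Since $\xi'(t)=O(t^2)$, in both cases $g<0$ on an interval $(0,q_*)$ that depends only on $\xi$.

If $\zeta_\beta=\delta_0$, then $\gamma(0)=\beta$. Otherwise, by (P2), the support has a smallest positive point $q\geq q_*$, and
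\[
g(q)=0,\qquad\int_0^qg\geq0,\qquad\gamma=\gamma(0)\text{ on }[0,q).
\]

On the sphere, put $L=\hat\gamma(0)$ and $y=\gamma(0)q/L$. For $t\leq q$ we have $\int_0^t\hat\gamma^{-2}=t/(L(L-\gamma(0)t))\geq t/L^2$. The equation $g(q)=0$ gives $L^{-2}=(1-y)\xi'(q)/q$. Thus
\[
\xi(q)\geq\tfrac12(1-y)q\xi'(q)\geq\tfrac32(1-y)\xi(q),
\]
so $y\geq1/3$. As $L^{-2}\leq\xi'(1)$, we get $\gamma(0)\geq\frac13\xi'(1)^{-1/2}$.

On the cube, Girsanov's theorem shows that removing the drift of $Y$ on $[0,q]$ changes its law by at most $C\gamma(0)$ in total variation, from any starting point and time. Let $\bar Y$ be the driftless process and let $\bar\Gamma(t)=\E\big[\E[\Phi_x(q,\bar Y_q)|\bar Y_t]^2\big]$. Then $|\Gamma-\bar\Gamma|\leq C\gamma(0)$ on $[0,q]$. Since $\Phi_x(q,\cdot)$ is odd, its Hermite expansion gives
\[
\bar\Gamma(t)\leq\frac{\xi'(t)}{\xi'(q)}\bar\Gamma(q)\leq\frac{t^2}{q^2}\bar\Gamma(q).
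\]
Using $\Gamma(q)=q$, we find $\Gamma(t)\leq t^2/q+C\gamma(0)$. Now $\int_0^qg\geq0$ implies
\[
C\gamma(0)\geq\int_0^{q_*}\xi''(t)(t-t^2/q_*)\,dt>0.\qedhere
\]
\end{proof}

The first estimate below rests on the fractional moment form of Guerra's bound, due to Talagrand \cite{Tal07}. We recall the argument in order to cover odd degrees and both state spaces.

\begin{lem}\label{lem:tail}
For every $\beta\in(0,\infty]$ there is $\kappa\in(0,1]$ such that, for each fixed $u\in(0,1]$, and uniformly over $|a|\leq1$,
\begin{align}
\prob\big(F(\Omega;H)\geq f+u\big)&\leq e^{-\kappa uN+o(N)},\label{eq:tail}\\
\E F(\Omega;H+N\ip a\cdot)&\leq f+\tfrac\chi2|a|^2+o(1).\label{eq:field}
\end{align}
\end{lem}

\begin{proof}
Suppose first that $\beta<\infty$. Then \eqref{eq:field} follows from (P3) and Lemma~\ref{lem:atom}.

Let $\zeta$ have atoms $0=q_0<\dots<q_k=1$, and put $m=\zeta(\{0\})$. Guerra's interpolation \cite[Chapter 3]{Pan13} runs on pairs $(x,\omega)$, where $\omega\in\mathbb N^k$ is a leaf of the Ruelle cascade of $\zeta$. In that interpolation, replace $H(x)$ by $H^{\omega_1}(x)$, where $H^1,H^2,\dots$ are independent copies of $H$. The endpoint containing the cavity fields is unchanged. At the other endpoint, the cascade recursion replaces $\E\log Z_\beta$ by $m^{-1}\log\E Z_\beta^m$.

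When $\omega_1\neq\omega_1'$, the cascade overlap $q$ is zero and all the covariances in the interpolation vanish. The derivative of the interpolating free energy is therefore
\[
-\frac{\beta^2}2\E\Big\langle\one_{\{\omega_1=\omega_1'\}}\big(\xi(R)-\xi(q)-\xi'(q)(R-q)\big)\Big\rangle,\qquad R=\ip x{x'}.
\]
As usual, one adds a perturbation of variance $o(N)$ that depends only on $x$. Talagrand's positivity principle holds uniformly over the measure being perturbed \cite{Pan07}, and gives $\E\langle\one_{\{R<-\epsilon\}}\rangle\to0$ for each $\epsilon>0$. Since $\xi$ is convex on $[0,1]$, the derivative is at most $o(1)$. Hence
\[
\frac1{mN}\log\E Z_\beta^m\leq\mathcal P(\zeta)+o(1).
\]
The left side is nondecreasing in $m$. Let $\kappa=\frac12\min(\beta,\kappa_0,1)$. By Lemma~\ref{lem:atom}, we can approximate $\zeta_\beta$ by measures $\zeta$ with $m\geq\kappa/\beta$. Thus $\E e^{\kappa NF(\Omega;H)}\leq e^{\kappa Nf+o(N)}$, and \eqref{eq:tail} follows.

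The constants do not depend on $\beta\geq1$. For $(K+1)N$-Lipschitz potentials, the free energies at $\beta$ and at $\infty$ differ by $O(\beta^{-1}\log\beta)$, uniformly in $N$. Letting $\beta\to\infty$ and using \eqref{eq:reg} gives the case $\beta=\infty$.
\end{proof}

\section{Free Energy Estimates}

From now on $\beta\in(0,\infty]$ is fixed. Let $H'$ be an independent copy of $H$, and let $\prob'$ and $\E'$ refer to $H'$ alone. Set
\[
H_\theta=H\cos\theta+H'\sin\theta,\qquad\dot H_\theta=-H\sin\theta+H'\cos\theta.
\]
For each $\theta$, these are two independent copies of $H$. The main goal of this section is the following estimate. Its important feature is that $c_1$ does not depend on $r$.

\begin{prop}\label{prop:decay}
There is $c_1\in(0,1)$ with the following property. For every $r>0$ and every sufficiently small $\theta>0$, depending on $r$, with overwhelming probability,
\[
\sup_{|y|=1}\E'F(\Cp(y,r);H_\theta)\leq f-c_1\theta^2.
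\]
\end{prop}

\subsection{An Overlap Gap at the Origin}
For $A\subset\Omega^n$, let $F^{(n)}(A)=(\beta nN)^{-1}\log\int_Ae^{\beta\sum_iH(x_i)}$, with the corresponding supremum when $\beta=\infty$. Let $\cT_q$ be the set of $n$-tuples whose pairwise overlaps are all within $1/n$ of $q$. The next proof uses Subag's uniform concentration argument \cite{Sub}.

\begin{lem}\label{lem:gap}
Let $q_1=(4K\chi)^{-2}$ and $0<q_0<q_1$. For each sufficiently large $n$, with overwhelming probability,
\[
F^{(n)}(\cT_q)\leq f-\frac{q_0}{8\chi}\qquad\text{for all }q\in[q_0,q_1].
\]
\end{lem}

\begin{proof}
Take a $1/n$-net of the unit ball with at most $(3n)^N$ points. For $b$ in the net, let $\cT(b)$ be the set of tuples for which all $\ip{x_i}b$, and all $\ip{x_i}{x_j}$ with $i\neq j$, are within $7/n$ of $|b|^2$. By approximating the mean of a tuple, we see that $\cT_q$ is covered by the sets $\cT(b)$ with $||b|^2-q|\leq4/n$.

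On $\cT(b)$, the variance of $\frac1n\sum_iH(x_i)-H(b)$ is at most $CN/n$. Thus $F^{(n)}(\cT(b))-H(b)/N$ exceeds its mean by $n^{-1/3}$ with probability at most $2e^{-n^{1/3}N/C}$. For large $n$, this allows a union bound over the net. By \eqref{eq:field} with $a=b/\chi$, the mean is at most
\[
\E F\big(\{x:\ip xb\geq|b|^2-7/n\};H\big)\leq f-\frac{|b|^2}{2\chi}+\frac7n+o(1).
\]
Together with \eqref{eq:reg}, this gives
\[
F^{(n)}(\cT_q)\leq f-\frac q{2\chi}+Kq^{3/2}+Cn^{-1/3}+\frac{\log3n}{\beta n}+o(1).
\]
It remains to note that $Kq^{3/2}\leq q/(4\chi)$ for $q\leq q_1$.
\end{proof}

\subsection{Caps Under Resampling}
We first prove Proposition~\ref{prop:decay} with a constant that depends on the cap.

\begin{lem}\label{lem:smallcap}
Let $q\in(0,1)$, $\theta\in(0,\frac12]$ and $c(q)=\kappa\xi(q)^2/8$. With overwhelming probability,
\[
\sup_{|y|=1}\E'F(\Cp(y,q);H_\theta)\leq f-c(q)\theta^2.
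\]
\end{lem}

\begin{proof}
Fix an $H$ and a $y$ for which the bound fails. By concentration, $F(\Cp(y,q);H_\theta)\geq f-2c(q)\theta^2$ with $\prob'$-probability at least $\frac12$. Let $a=\kappa\xi(q)\sin\theta$, and shift $H'$ by $aN\xi(\ip y\cdot)$. This shift has Cameron--Martin norm $a\sqrt N$, and it raises $H_\theta$ on the cap by at least $aN\xi(q)\sin\theta$. Therefore
\[
\prob'\big(F(\Omega;H_\theta)\geq f+u\big)\geq e^{-a^2N/2-o(N)},\qquad u=\kappa\xi(q)^2\big(\sin^2\theta-\tfrac14\theta^2\big).
\]
Since $H_\theta$ has the law of $H$, \eqref{eq:tail} shows that the set of such $H$ has probability at most $e^{-(\kappa u-a^2/2)N+o(N)}$. Finally, $\kappa u-a^2/2\geq\kappa^2\xi(q)^2\theta^2/8$, because $\sin^2\theta\geq\frac34\theta^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:decay}]
Let $c_0=c(q_1/2)$ and $c_1=c_0/2$. We may assume that $r^2<q_1$. Put $q_0=r^2/2$ and take $n$ large. Fix a regular $H$ that satisfies Lemma~\ref{lem:gap}, and Lemma~\ref{lem:smallcap} with $q=q_1/2$. Suppose that $\E'F(\Cp(y,r);H_\theta)>f-c_1\theta^2$ for some $y$.

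With $\prob'$-probability $1-o(1)$, the process $H'$ is regular and $F(\Cp(y,r);H_\theta)\geq f-\frac23c_0\theta^2$. Let $\nu$ be the average of $\pi(\cdot\,|\Cp(y,r);H_\theta)$ over $H'$, conditioned on this event. For each $y'$, we have $F(\Cp(y',q_1/2);H_\theta)\leq f-\frac56c_0\theta^2$ with $\prob'$-probability $1-o(1)$. Hence
\[
\sup_{y'}\nu(\Cp(y',q_1/2))=o(1).
\]
Any fixed number of independent samples from $\nu$ therefore have pairwise overlaps below $q_1/2$, with probability $1-o(1)$.

Color each pair of samples by the multiple of $1/n$ nearest to its overlap. By Ramsey's theorem, if there are enough samples, then $n$ of them form a tuple in some $\cT_q$. Their mean has norm at least $r$, so $q\geq r^2-2/n\geq q_0$. Also $q\leq q_1/2+1/n\leq q_1$. Thus, for some $q\in[q_0,q_1]$, the probability $\nu^{\otimes n}(\cT_q)$ is bounded below independently of $N$.

On the conditioning event, $|H_\theta-H|\leq C\theta N$. So $\nu$ has density at most $\exp(\beta(H-fN+C\theta N))$ if $\beta<\infty$, and is supported on $\{H\geq(f-C\theta)N\}$ if $\beta=\infty$. In either case, $F^{(n)}(\cT_q)\geq f-C\theta-o(1)$. This contradicts Lemma~\ref{lem:gap} once $C\theta<q_0/(8\chi)$.
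\end{proof}

\subsection{Small Translations}
Regularity gives $|H'(z)-H'(z-v)|\leq KN|v|$. On the states that matter for $H_\theta$, we need to gain a further small factor.

\begin{lem}\label{lem:translate}
There is $C_0=C_0(\xi,\beta)$ such that the following holds for $r\in(0,\frac14]$ and all small $\theta_0>0$. Let
\[
A_v=\{z\in\Omega:H'(z)-H'(z-v)\leq-C_0r\theta_0N\}.
\]
With overwhelming probability, for all $|v|\leq2r$ and $\theta\in[0,\theta_0]$,
\[
\prob'\big(F(A_v;H_\theta)>f-3K\theta_0^2\big)\leq e^{-cN}.
\]
\end{lem}

\begin{proof}
Consider the centered Gaussian process
\[
\Psi(z)=H'(z)\sin\theta-\frac{\theta_0}r\big(H'(z)-H'(z-v)\big).
\]
On the unit ball, the map $z\mapsto z^{\otimes k}-(z-v)^{\otimes k}$ is bounded by $C|v|$ and is $C|v|$-Lipschitz. Hence $\Psi$ has variance at most $C\theta_0^2N$, and its increments are dominated by those of $C\theta_0\sqrt N\ip Gz$, where $G$ is a standard Gaussian vector.

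The Sudakov--Fernique inequality allows a common deterministic term, and holds for free energies as well as for maxima. For regular $H$ it gives
\[
\E'F(\Omega;H\cos\theta+\Psi)\leq\E_GF(\Omega;H+C\theta_0\sqrt N\ip G\cdot)+K\theta_0^2.
\]
The right side does not depend on $v$ or $\theta$. By \eqref{eq:field} and concentration in $H$, it is at most $f+C\theta_0^2$ with overwhelming probability. Concentration in $H'$ then gives $F(\Omega;H\cos\theta+\Psi)\leq f+(C+1)\theta_0^2$, outside a set of $\prob'$-probability $e^{-cN}$. On $A_v$ we have $H_\theta\leq H\cos\theta+\Psi-C_0\theta_0^2N$. Take $C_0=C+1+3K$.
\end{proof}

\section{A Stability Inequality for Reversible Dynamics}

This section is deterministic. Let $R_U=(I-T\cL_U)^{-1}$. This is the transition kernel of the dynamics run for an independent time of mean $T$, which is exponential on the sphere and geometric on $\{0,1,\dots\}$ on the cube.

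Let $U_1,\dots,U_n$ and $V_1,\dots,V_n$ be potentials, smooth in the spherical case, and put $U_0=V_0=0$. Under $\prob^\lambda$, let $Y_0$ be uniform, and let $Y_j$ be drawn from $R_{U_j+\lambda V_j}(Y_{j-1},\cdot)$. We observe this chain through a sum
\[
\Sigma=g_1(Y_1)+\dots+g_n(Y_n),
\]
where the $g_j$ are measurable maps from $\Omega$ to a finite abelian group $\G$.

\begin{prop}\label{prop:stability}
Suppose that $\|V_j\|_\infty\leq L\leq1$ for all $j$, and let
\[
M=n+\log|\G|+\sum_{j=1}^n\|U_j-U_{j-1}\|_\infty.
\]
There is a universal constant $C$ such that, for every $\sigma\in\G$,
\[
\prob^1(\Sigma=\sigma)\leq e^{CLM}\big(\prob^0(\Sigma=\sigma)+3|\G|^{-2}\big).
\]
\end{prop}

\begin{rem}
The bound does not involve $T$. Moreover, the cost of the observation is $\log|\G|$ rather than $n\log|\G|$, because adding $g_j(Y_j)$ to a running sum is a bijection of $\Omega\times\G$.
\end{rem}

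\begin{proof}
Fix $\lambda\in[0,1]$, and put $W_j=U_j+\lambda V_j$, $R_j=R_{W_j}$ and $\epsilon=|\G|^{-2}$. We work on $\Omega\times\G$, with $R_j$ acting on the first coordinate. Write $\int_j$ for integration against $e^{W_j}dx$ times counting measure. Define forward and backward functions by $u_j=R_j\hat u_j$, $h_j=R_j\hat h_j$, and
\begin{align*}
\hat u_1(x,a)&=e^{-W_1(x)}(\one_{\{a=0\}}+\epsilon),&\hat u_{j+1}(x,a+g_j(x))&=e^{W_j(x)-W_{j+1}(x)}u_j(x,a),\\
\hat h_n(x,a)&=\one_{\{a+g_n(x)=\sigma\}}+\epsilon,&\hat h_j(x,a)&=h_{j+1}(x,a+g_j(x)).
\end{align*}
All of these are bounded and bounded away from zero. By reversibility, for every $j$,
\[
\int_j\hat u_jh_j=\int_ju_j\hat h_j=Q(\lambda):=\prob^\lambda(\Sigma=\sigma)+2\epsilon+\epsilon^2|\G|.
\]
It suffices to show that $|Q'|\leq CLMQ$.

Fix $j$ and drop it from the notation. Let $\cE$ be the Dirichlet form of $\cL_W$, summed over $\G$. Thus $\cE(u,h)$ is $\frac1{2N}\int\nabla u\cdot\nabla h$ on the sphere. On the cube it is a sum over edges $\{x,y\}$ of $(u(x)-u(y))(h(x)-h(y))$, with weights proportional to $(e^{-W(x)}+e^{-W(y)})^{-1}$. Let $|\cE|(u,h)$ be the same expression with absolute values inside. For all $\phi$ in the form domain,
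\begin{equation}\label{eq:weak}
\int u\phi+T\cE(u,\phi)=\int\hat u\phi,\qquad\int h\phi+T\cE(h,\phi)=\int\hat h\phi.
\end{equation}
The weights in \eqref{eq:weak} are smooth in $\lambda$, with logarithmic derivatives bounded by $L$. Differentiate the second equation in $\lambda$ with $\hat h$ held fixed, and then take $\phi=u$. This shows that the contribution of $\partial_\lambda R_j$ to $Q'$ is at most
\begin{equation}\label{eq:response}
L\Big(Q+\int uh+T|\cE|(u,h)\Big)
\end{equation}
in absolute value.

We bound \eqref{eq:response} by entropy production. Set
\[
J(u;h)=\cE\big(u,h(1+\log u)\big)-\cE(h,u\log u).
\]
On the sphere, $J(u;h)=\frac1{2N}\int h|\nabla u|^2/u$. On the cube, an edge $\{x,y\}$ contributes its weight times $h(x)D(u(y),u(x))+h(y)D(u(x),u(y))$, where
\[
D(a,b)=a\log(a/b)-a+b\geq(\sqrt a-\sqrt b)^2.
\]
For positive numbers,
\[
|a-b||c-d|\leq(\sqrt a-\sqrt b)^2(c+d)+(\sqrt c-\sqrt d)^2(a+b).
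\]
In both cases, therefore, $|\cE|(u,h)\leq J(u;h)+J(h;u)$.

Take $\phi=h(1+\log u)$ in the first equation of \eqref{eq:weak} and $\phi=u\log u$ in the second. Subtracting gives
\[
\int uh+TJ(u;h)=Q+\int\hat uh\log u-\int u\hat h\log u.
\]
Since $\log u\leq\log\hat u+u/(2\hat u)+\log2-1$, we obtain
\[
\frac12\int uh+TJ(u;h)\leq Q+\int\hat uh\log\hat u-\int u\hat h\log u.
\]
Add this to the same inequality with $(u,\hat u)$ and $(h,\hat h)$ interchanged. Restoring the index,
\begin{equation}\label{eq:entropy}
\int_ju_jh_j+T|\cE_j|(u_j,h_j)\leq2Q+a_j-b_j,
\end{equation}
where $a_j=\int_j\hat u_jh_j\log(\hat u_j/h_j)$ and $b_j=\int_ju_j\hat h_j\log(u_j/\hat h_j)$.

These terms telescope. The change of variables $(x,a)\mapsto(x,a+g_j(x))$ gives
\[
a_{j+1}-b_j=\int_j(W_j-W_{j+1})u_j\hat h_j\leq Q\|W_{j+1}-W_j\|_\infty.
\]
Let $D_0=\sum_j\|W_j-W_{j-1}\|_\infty\leq2M$. As the $R_j$ are Markov kernels, $h_1\geq\epsilon$ and $u_n\geq\epsilon e^{-D_0}$. Also $\hat u_1\leq2e^{D_0}$ and $\hat h_n\leq2$. Hence $a_1-b_n\leq2Q(D_0+\log(2/\epsilon))$. Summing \eqref{eq:entropy} over $j$ and using \eqref{eq:response} gives $|Q'|\leq CLMQ$.
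\end{proof}

\section{Proof of Main Theorem}

We first enlarge the set in Proposition~\ref{prop:main} to a union of subexponentially many caps, each described by a few points of the trajectory. We then show that the dynamics cannot anticipate the disorder inside these caps, and compare this with Proposition~\ref{prop:decay}.

Rotations of the sphere and sign changes of the cube act transitively, preserve the law of $H$, and commute with the dynamics. We may thus assume that $X_0$ is uniform. The copy $H'$ is independent of $(H,X)$. Since $\alpha<1-2/p$, we can fix $b$ with $1/p<b<(1-\alpha)/2$. Set
\[
\eta=N^{-b},\qquad s=\frac\eta{\log N},\qquad k_0=\frac1{2\eta s}.
\]
Then each of $N\eta^p$, $k_0N^{\alpha-1}$ and $(\eta\sqrt N)^{-1}$ tends to zero polynomially fast.

\subsection{The Shadow of a Trajectory}
On the cube, we observe the process at the integer times $\tau_1<\tau_2<\cdots$ in $[0,T]$, and set $y_i=X_{\tau_i}$.

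On the sphere, we first lengthen each constancy interval of the schedule by an independent uniform variable in $[0,N^{-10}]$. The old and new schedules differ for a total time of at most $N^{-8}$. For regular $H$, the Girsanov log-density between the two path laws thus has quadratic variation at most $N^{-6}$, and exceeds $1$ with probability at most $e^{-N^2}$. It therefore suffices to prove Proposition~\ref{prop:main} for the new schedule.

We then let $\tau_1<\tau_2<\cdots$ be an independent Poisson process of intensity $N^{10}$ on $[0,T]$. We obtain $y_i$ by rounding the coordinates of $X_{\tau_i}$ toward zero, to multiples of $N^{-2}$. With overwhelming probability, there are at most $2N^{10}T$ observation times, they meet every subinterval of length $N^{-8}$, and $X$ moves by at most $1/N$ on every such interval. The last claim follows from the Gaussian tail bound for the martingale part of each coordinate. We call the observations \emph{good} on this event. On the cube they are always good.

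For an integer vector $\bn=(n_i)$ indexed by the observations, and $z\in\Omega$, define
\[
v_\bn=s\sum_in_iy_i,\qquad\psi_\bn(z)=1-|z-v_\bn|^2-2\eta s\|\bn\|_1.
\]
Fix $r\in(0,\frac14]$, and define the \emph{shadow} of the trajectory by
\[
\cS=\bigcup_\bn\mathcal C_\bn,\qquad\mathcal C_\bn=\{z\in\Omega:\psi_\bn(z)\geq r^2\}.
\]
Only vectors with $1\leq\|\bn\|_1\leq k_0$ contribute, and we restrict to these. For good observations there are $e^{o(N)}$ of them. The set $\mathcal C_\bn$ is determined by the pair $(v_\bn,\|\bn\|_1)$. On it, $2\ip{v_\bn}z\geq r^2+|v_\bn|^2$, so it lies in $\Cp(v_\bn/|v_\bn|,r)$.

We say that $\bn$ \emph{shields} $z$ if $z\in\mathcal C_\bn$, $|v_\bn|\leq2r$, and
\[
|\ip{X_t}{z-v_\bn}|\leq3\eta\qquad\text{for all }t\leq\max\{\tau_i:n_i\neq0\}.
\]
The next lemma is a form of $\ell^1$-penalized sparse approximation.

\begin{lem}\label{lem:shadow}
Suppose that the observations are good and $N$ is large. Then $\cS$ contains every $z$ with $\max_{t\leq T}|\ip{X_t}z|\geq2r$. Moreover, every $z\in\cS$ with $|\ip{X_0}z|<r/2$ is shielded by some $\bn$.
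\end{lem}

\begin{proof}
For the first claim, choose $i$ with $|\ip{y_i}z|\geq2r-o(1)$. Take $n_i=\pm\lfloor2r/s\rfloor$, with all other entries zero. Then $\psi_\bn(z)\geq4r^2-o(1)$.

For the second, let $\ell$ be the least index such that $\psi_\bn(z)\geq r^2$ for some $\bn$ supported on $\{1,\dots,\ell\}$. If $\ell=1$, then $z\in\Cp(\pm y_1/|y_1|,r)$, which is excluded. Among vectors supported on $\{1,\dots,\ell\}$, let $\bn$ maximize $\psi_\bn(z)$. Write $v=v_\bn$, $w=z-v$ and $k=\|\bn\|_1$, and note that $|w|\leq1$.

Transferring the entry $n_\ell$ to the index $\ell-1$ does not increase $k$. It moves $v$ by at most $sk_0|y_\ell-y_{\ell-1}|\leq(\eta\sqrt N)^{-1}$. By minimality of $\ell$, it follows that $\psi_\bn(z)\leq r^2+o(1)$.

Changing one entry of $\bn$ by $\pm1$ cannot increase $\psi_\bn(z)$. Hence, for $i\leq\ell$,
\[
|\ip{y_i}w|\leq\eta+\frac s2,\qquad\operatorname{sign}(n_i)\ip{y_i}w\geq\eta-\frac s2\quad\text{if }n_i\neq0.
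\]
The first inequality gives $|\ip{X_t}w|\leq3\eta$ for $t\leq\tau_\ell$. The second gives
\[
\psi_\bn(z)=|v|^2+2\ip vw-2\eta sk\geq|v|^2-s^2k_0=|v|^2-o(1).
\]
Thus $|v|\leq2r$.
\end{proof}

\subsection{Shielded Directions Are Typical}
The next lemma is the only place where reversibility is used.

\begin{lem}\label{lem:lookahead}
Fix $\theta$ and $\epsilon>0$. Let $B_\bn$ be the set of $z$ that are shielded by $\bn$ and satisfy $|\dot H_\theta(z-v_\bn)|\geq\epsilon N$. With overwhelming probability,
\[
\pi\Big(\bigcup_\bn B_\bn\,\Big|\,\cS;H_\theta\Big)\leq e^{-cN}.
\]
\end{lem}

\begin{proof}
Since $B_\bn\subset\mathcal C_\bn\subset\cS$, we have $\pi(B_\bn|\cS;H_\theta)\leq\pi(B_\bn|\mathcal C_\bn;H_\theta)$. Here caps of free energy $-\infty$ are discarded. By Markov's inequality, it suffices to prove
\begin{equation}\label{eq:firstmoment}
\E\Big[\one_{\{H,H'\text{ regular}\}}\sum_\bn\pi(B_\bn|\mathcal C_\bn;H_\theta)\Big]\leq e^{-\epsilon^2N/2+o(N)}.
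\end{equation}

\emph{Step 1: patterns.} Given $\bn$, list in chronological order the times $\tau_i$ with $n_i\neq0$, together with the jumps of the schedule that precede the last of them. These times cut the path into $n\leq k_0+N^{1-\alpha}/\log N$ stages. The \emph{pattern} of $\bn$ records, for each stage, the entry $n_i$ at its end, or $0$ if it ends with a jump. There are $e^{o(N)}$ patterns, so we fix one. It determines $k=\|\bn\|_1$ and the inverse temperatures $\beta^{(1)}\leq\dots\leq\beta^{(n)}$ of the stages.

For a function $U$, consider the chain of Section 4 with potentials $\beta^{(j)}U$. Let $P_U(v)$ be the probability that its rounded positions, weighted by $s$ times the entries of the pattern, sum to $v$. Thus $\sum_vP_U(v)=1$. In lattice units, these sums are integer vectors with entries bounded by $N^3$. They are therefore determined by their images in $\G=(\Z/N^4\Z)^N$.

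Run the scheduled dynamics with $U$ in place of $H$. We claim that the expected number of $\bn$ with the given pattern and with $v_\bn=v$ is at most
\begin{equation}\label{eq:count}
e\big(N^{10}(T+1)\big)^nP_U(v)=e^{o(N)}P_U(v).
\end{equation}
Indeed, the durations of the stages sum to at most $T$. Independent exponential or geometric times give each such vector of durations a density, or mass, of at least $e^{-1}(T+1)^{-n}$. On the cube, each vector of durations comes from at most one $\bn$. On the sphere, these vectors have intensity at most $N^{10n}$, by Mecke's formula for the Poisson times and the density bound for the perturbed jump times. This proves \eqref{eq:count}.

\emph{Step 2: resampling one coordinate.} Fix $v$ with $|v|\leq2r$ and condition on $H_\theta$. The measure $\pi_v=\pi(\cdot\,|\mathcal C_\bn;H_\theta)$ is then fixed, as it depends only on $v$, $k$ and $H_\theta$. Fix $z$ in its support and put $w=z-v$, so that $\frac12\leq|w|\leq1$. Decompose
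\[
\dot H_\theta=\tilde H+\Xi\,\frac{\xi(\ip w\cdot)}{\xi(|w|^2)},\qquad\Xi=\dot H_\theta(w).
\]
The variable $\Xi$ is centered Gaussian with variance at most $N$, and is independent of $(\tilde H,H_\theta)$. Recall that $H=H_\theta\cos\theta-\dot H_\theta\sin\theta$. Let $H^*$ be obtained from this formula by replacing $\Xi$ with an independent copy $\Xi^*$.

Suppose that $H,H'$ are regular and $|\Xi^*|\leq N$. Then $\|H^*\|_\infty\leq CN$ and
\[
|H(x)-H^*(x)|\leq CN|\ip xw|^p.
\]
Let $\varphi:\R\to[0,1]$ be smooth, equal to $1$ on $[-4,4]$ and to $0$ off $[-5,5]$. Put
\[
V(x)=\varphi(\ip xw/\eta)\big(H(x)-H^*(x)\big),\qquad\text{so that}\quad\|V\|_\infty\leq CN\eta^p.
\]
We have $H=H^*+V$ on $\{|\ip xw|\leq4\eta\}$. The two dynamics thus give the same weight to paths that stay in $\{|\ip xw|\leq3\eta\}$. On the cube, this uses that neighbors are at distance $2/\sqrt N\leq\eta$.

Let $\mathcal N(v,z)$ be the expected number, given $H$, of vectors $\bn$ that have the given pattern, satisfy $v_\bn=v$, and shield $z$. By \eqref{eq:count}, $\mathcal N(v,z)\leq e^{o(N)}P_{H^*+V}(v)$. Apply Proposition~\ref{prop:stability} with $U_j=\beta^{(j)}H^*$ and $V_j=\beta^{(j)}V$. Here $L\leq CN\eta^p\log N$. Since the schedule is monotone, $M\leq CN\log N$. Thus $LM=o(N)$, and
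\[
\mathcal N(v,z)\leq e^{o(N)}\big(P_{H^*}(v)+3|\G|^{-2}\big).
\]

\emph{Step 3: summation.} Average the last bound over $\{|\Xi^*|\leq N\}$, an event of probability at least $\frac12$. Given $H_\theta$, the function $H^*$ is independent of $\Xi$ and has the same law as $H$. Consequently,
\[
\E\big[\one_{\{H,H'\text{ regular},\,|\Xi|\geq\epsilon N\}}\mathcal N(v,z)\,\big|\,H_\theta\big]\leq e^{-\epsilon^2N/2+o(N)}\big(\E[P_H(v)|H_\theta]+3|\G|^{-2}\big).
\]
The right side does not depend on $z$. Integrating against $\pi_v(dz)$ and summing over $v$ gives \eqref{eq:firstmoment}.
\end{proof}

\subsection{The Free Energy of the Shadow}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Let $C_1=C_0+2K$. We choose parameters in the following order. First take $r\leq\min(\rho/2,\frac14)$ with $C_1r\leq c_1/8$. Next take $\theta_0$ small enough for Proposition~\ref{prop:decay} and Lemma~\ref{lem:translate}, and with $3K\theta_0^2\leq r^2/(16\chi)$. Finally, let
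\[
\epsilon=c_1\theta_0/8,\qquad\delta=c_1\theta_0^2/8,
\]
and take $h$ with $\theta_0/h\in\mathbb N$ and $4Kh\leq c_1\theta_0/8$. Each estimate below holds with overwhelming probability, simultaneously for all $\theta$ in the finite grid $\{0,h,\dots,\theta_0\}$.

The shadow is independent of $H'$ and is covered by $e^{o(N)}$ caps of the form $\Cp(y,r)$. Proposition~\ref{prop:decay}, concentration in $H'$ and a union bound give
\begin{equation}\label{eq:upper}
F(\cS;H_{\theta_0})\leq f-\tfrac34c_1\theta_0^2.
\end{equation}
We show that this is incompatible with $F(\cS;H)>f-\delta$. By Lemma~\ref{lem:shadow}, that proves the proposition.

Assume then that $F(\cS;H)>f-\delta$. By convexity, $\E'F(\cS;H_\theta)\geq F(\cS;H\cos\theta)$. Regularity and concentration in $H'$ thus give
\begin{equation}\label{eq:lower}
F(\cS;H_\theta)\geq f-2K\theta_0^2.
\end{equation}
We claim that each of the following sets has exponentially small mass under $\pi(\cdot\,|\cS;H_\theta)$:
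\[
\{z:|\ip{X_0}z|\geq r/2\},\qquad\bigcup_{\bn:|v_\bn|\leq2r}A_{v_\bn},\qquad\bigcup_\bn B_\bn.
\]
For the first, $X_0$ is independent of $H_\theta$. So \eqref{eq:field} with $a=\pm rX_0/(2\chi)$, together with concentration, bounds its free energy by $f-r^2/(16\chi)\leq f-3K\theta_0^2$. The second has free energy at most $f-3K\theta_0^2+o(1)$, by Lemma~\ref{lem:translate} and a union bound over $\bn$. In both cases the claim follows from \eqref{eq:lower}. For the third, it is Lemma~\ref{lem:lookahead}.

By Lemma~\ref{lem:shadow}, any $z\in\cS$ outside these three sets is shielded by some $\bn$. With $v=v_\bn$,
\begin{align*}
\dot H_\theta(z)&=\dot H_\theta(z-v)-\big(H(z)-H(z-v)\big)\sin\theta+\big(H'(z)-H'(z-v)\big)\cos\theta\\
&\geq-(\epsilon+2Kr\theta_0+C_0r\theta_0)N\geq-\tfrac14c_1\theta_0N.
\end{align*}
Regularity gives $|\dot H_\theta|\leq2KN$ and $|H_{\theta+h}-H_\theta-h\dot H_\theta|\leq4Kh^2N$ on $\Omega$. By \eqref{eq:jensen},
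\[
F(\cS;H_{\theta+h})\geq F(\cS;H_\theta)-\tfrac38c_1\theta_0h-o(1).
\]
Summing over the grid yields
\[
F(\cS;H_{\theta_0})\geq f-\delta-\tfrac38c_1\theta_0^2-o(1)=f-\tfrac12c_1\theta_0^2-o(1).
\]
This contradicts \eqref{eq:upper}.
\end{proof}

\subsection{Ground States and Gibbs Measures}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part (1)]
Apply Proposition~\ref{prop:main} with $\beta=\infty$ and $\rho=1$, and halve $\delta$.
\end{proof}

For part (2), we need to know that a typical Gibbs sample is correlated with a set of substantial Gibbs mass.

\beg}{}% 
\begin{lem}\label{lem:light}
Let $\beta_c<\beta<\infty$, and let $\rho>0$ satisfy $\xi(\rho)<\int\xi\,d\zeta_\beta$. For $\epsilon>0$, set
\[
\Lambda=\big\{x\in\Omega:\pi_\beta(\{z:|\ip xz|\geq\rho\})\leq e^{-\epsilon N}\big\}.
\]
There is $c'>0$ such that $\pi_\beta(\Lambda)\leq e^{-c'N}$ with overwhelming probability.
\end{lem}

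\begin{proof}
Suppose that $\pi_\beta(\Lambda)>e^{-c'N}$, where $c'\leq\epsilon/2$. Let
\[
\phi(t)=\frac1N\E'\log\int_\Lambda e^{tH'}d\pi_\beta.
\]
Gaussian integration by parts gives $\phi'(t)=t\,\E'\langle1-\xi(\ip x{x'})\rangle_t$, where $x,x'$ are independent samples from the tilted measure on $\Lambda$. For regular $H'$, the event $|\ip x{x'}|\geq\rho$ has tilted probability at most $e^{(4Kt-\epsilon+c')N}$. So for $t<\epsilon/(8K)$,
\[
\phi(t)\geq-c'+\tfrac12t^2(1-\xi(\rho))-o(1).
\]
On the other hand, $\beta H+tH'$ has the law of $\sqrt{\beta^2+t^2}\,H$. By (P1) and concentration in $H$, with overwhelming probability,
\[
\phi(t)\leq\frac1N\E'\log\int_\Omega e^{tH'}d\pi_\beta\leq\tfrac12t^2\Big(1-\int\xi\,d\zeta_\beta+o_t(1)\Big)+c',
\]
where $o_t(1)\to0$ as $t\to0$. Choosing $t$ small, and then $c'$ small, gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, part (2)]
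By (P1), we can choose $\rho$ as in Lemma~\ref{lem:light}. Let $\delta$ be given by Proposition~\ref{prop:main}, and take $\epsilon=\beta\delta/2$. With overwhelming probability, $F(\Omega;H)\geq f-\delta/2$, and so $X_t\in\Lambda$ for all $t\leq T$. By Markov's inequality, with overwhelming probability over $H$,
\[
\prob\big(X_t\in\Lambda\text{ for all }t\leq T\,\big|\,H\big)\geq1-e^{-cN}.
\]
Since $\pi_\beta(\Lambda)\leq e^{-c'N}$ by Lemma~\ref{lem:light}, the bound on the total variation distance follows.
\end{proof}

\end{document}
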